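\documentclass[11pt,a4paper,leqno,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\def\e{{\varepsilon}}
\def\de{\partial}
\def\vt{\vartheta}

\title[Morse index one in the plane]{Bounded solutions of Morse index one in the plane:
symmetry and monotonicity for arbitrary nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the bounded solutions of Morse index one of
\[
-\Delta u=f(u)\qquad\text{in }\R^2
\]
for every $f\in C^1(\R)$. Such a solution has exactly one critical point. Either it is
radial and strictly monotone about this point, or it is a saddle with four ends and two
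orthogonal symmetry axes, strictly monotone in the angular variable in each quadrant.

We assume no convexity or nondegeneracy of $f$, and no sign, decay or energy condition on
$u$. The proof uses the $P$-function and the direction of the gradient as independent
variables. In these variables symmetry follows from Wirtinger's inequality, whatever $f$ is.
\end{abstract}

{\small
\noindent{\bf Keywords:} semilinear elliptic equations, symmetry and monotonicity, entire
solutions, Morse index, four-ended solutions, $P$-function.}

\section{Introduction}
This paper is concerned with bounded classical solutions of
\begin{equation}\label{P}
-\Delta u=f(u)\qquad\text{in }\R^2,
\end{equation}
where $f\in C^1(\R)$. We fix a primitive $F$ of $f$. The Morse index $m(u)$ is the supremum
of the dimensions of the subspaces of $C^1_0(\R^2)$ on which
\[
Q_u(\phi,\phi):=\int_{\R^2}|\nabla\phi|^2-f'(u)\phi^2\,dx
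\]
is negative definite. We ask how much of the shape of $u$ is determined by $m(u)$.

When $m(u)=0$ the answer is known for every $f$: the solution is constant, or it is a strictly
monotone function of one variable. This is the stable form of De Giorgi's conjecture in the
plane, see \cite{BCN}, \cite{GG} and \cite{D}. The next case, $m(u)=1$, is the one met in
mountain pass and constrained minimization problems. Two lines of research bear on it, and
both restrict the nonlinearity.

The first derives symmetry from a bound on the index when $f$ or $f'$ is convex. It began with
\cite{Pa} and \cite{PW} in balls and annuli, and was carried to unbounded domains in
\cite{GPW} under the condition $|\nabla u|\in L^2$. Gladiali \cite{G} treated planar solutions
invariant under a rotation of angle $2\pi/k$. If their index among invariant functions is at
most two, they are either radial, or symmetric about an axis and strictly monotone in the
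angle in sectors of opening $\pi/k$. In these works convexity serves to compare the linearized
operator with the operator that governs the difference between $u$ and its reflection.

The second line concerns the Allen--Cahn equation and its nondegenerate double well
relatives. There, solutions of index one have four ends by the work of Wang and Wei
\cite{WW}, see also Mantoulidis \cite{M}. The symmetry of four-ended solutions is due to Gui
\cite{Gui2}, and these solutions are studied further in \cite{KLP} and \cite{GLW}. They have
infinite Dirichlet energy, so the first line does not apply to them. Finite index solutions
for other classes of $f$ were investigated by Dancer \cite{D}.

Our main result shows that the two shapes found in these works are the only possible ones, for
every nonlinearity.

\begin{theorem}\label{teo:1}
Let $f\in C^1(\R)$ and let $u$ be a bounded solution of \eqref{P} with $m(u)=1$. Then $u$ has
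exactly one critical point, which is nondegenerate. After a rigid motion this point is the
origin and one of the following alternatives holds.
\begin{enumerate}[\rm(i)]
\item The solution is radial and strictly monotone in $|x|$. Its limit $\ell$ at infinity
satisfies $f(\ell)=0$, $f'(\ell)\le0$ and $F(\ell)<F(u(0))$.
\item The solution is even in $x_1$ and in $x_2$, and
\[
\frac{\de u}{\de x_1}>0>\frac{\de u}{\de x_2}\qquad\text{for }x_1,x_2>0 .
\]
In particular it is strictly decreasing in the angular variable in the first quadrant. Its
range is an interval $(a,b)$ with
\begin{equation}\label{eq:wells}
f(a)=f(b)=0,\qquad F(s)<F(a)=F(b)\quad\text{for }a<s<b ,
\end{equation}
and there is $\gamma\in(0,\frac\pi2)$ such that
\[
\lim_{r\to\infty}u(r\cos\theta,r\sin\theta)=
\begin{cases} b&\text{if }0\le\theta<\gamma,\\ a&\text{if }\gamma<\theta\le\frac\pi2 .\end{cases}
\]
\end{enumerate}
\end{theorem}

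Alternative (ii) is the conclusion of \cite{G} with $k=2$, but here the invariance is proved
rather than assumed. Both alternatives occur, see Section \ref{se:7}. The theorem has the
following immediate consequence.

\begin{corollary}\label{cor:1}
Let $u$ be a bounded solution of \eqref{P} with $m(u)=1$. If $u$ has a limit at infinity, or
if no pair $a<b$ satisfies \eqref{eq:wells}, then $u$ is radial and strictly monotone about
some point.
\end{corollary}

To our knowledge Theorem \ref{teo:1} is the first classification of this kind with no
structural assumption on $f$. The zeros of $f$ may be degenerate to infinite order, and they
may accumulate or fill intervals. Hence there is no rate of convergence at infinity, which is
the usual starting point of the moving plane method \cite{GNN} and of the analysis of ends.
The statement parallels the theorem of L\'opez and Ros \cite{LR} on complete minimal surfaces
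of index one.

\medskip

Let us explain the proof. We set
\[
P:=\tfrac12|\nabla u|^2+F(u)
\]
and denote by $\vt$ the angle of $\nabla u$. The bound on the index controls the nodal sets of
all the directional derivatives of $u$. From this, and from a balance of forces which excludes
closed nodal lines, we deduce in Section \ref{se:3} that there is a single critical point and
that $(P,\vt)$ are global coordinates on its complement.

In Section \ref{se:4} we compare $u$ with its reflection at points having the same values of
$P$ and $\vt$, instead of at the same point $x$. The resulting equation has the zero order
coefficient $1$, independently of $f$. Wirtinger's inequality then does the work for which
convexity was needed. It reduces the symmetry of $u$ to that of one bounded function of $\vt$,
defined at infinity. In Sections \ref{se:5} and \ref{se:6} we determine this function by
showing that the level sets have asymptotic directions and counting their ends.

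Several ingredients come from earlier work. The rotation of the nodal lines of directional
derivatives is an idea of Cabr\'e and Chanillo \cite{CC}. The function $P$ is the one in
Modica's estimate \cite{Mo}, and the angle of the gradient was used for rigidity by Farina
\cite{F} and by Hamel and Nadirashvili \cite{HN}. The conservation law \eqref{eq:omega}
underlies the Hamiltonian identities of \cite{Gui1}; for its potential, the Airy stress
function, see \cite{S} and \cite{LY}. The proof of Proposition \ref{prop-3.3} is related in
spirit to Brock's continuous symmetrization \cite{B}. The comparison in the variables
$(P,\vt)$ appears to be new.

Finally we point out the limits of the result. Unlike \cite{G}, we do not allow $f$ to depend
on $|x|$, and we do not know whether Theorem \ref{teo:1} remains true for $m(u)=2$. It is
false for $m(u)=3$: the explicit six-ended solutions of the elliptic sine-Gordon equation have
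index three \cite{LW}, and for generic asymptotic directions they have no symmetry axis.

\section{Notations and preliminary results}\label{se:2}
Let $u$ be a bounded solution of \eqref{P}. By elliptic estimates $u$ is bounded in
$C^{2,\alpha}$ on unit balls, uniformly with respect to the center. We identify the unit
circle $\mathcal S$ with $\R/2\pi\Z$ and write $w^\perp:=(-w_2,w_1)$. For $e\in\mathcal S$ we
put
\[
u_e:=e\cdot\nabla u,\qquad Z_e:=\{u_e=0\}.
\]
The function $u_e$ is a bounded $C^1$ solution of $-\Delta v=f'(u)v$. Its nodal domains are
the components of $\R^2\setminus Z_e$. By the theorem of Hartman and Wintner \cite{HW}, near
any of its zeros a nontrivial solution of this linear equation is asymptotic to a nonzero
homogeneous harmonic polynomial. In particular unique continuation holds.

Let $q:=|\nabla u|$. Where $q>0$ we write $\nabla u=q\nu$, with $\nu=(\cos\vt,\sin\vt)$. Using
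\eqref{P} we find
\begin{equation}\label{eq:conj}
\nabla P=(D^2u-\Delta u\,\mathrm{Id})\nabla u=q^2(\nabla\vt)^\perp ,
\end{equation}
the last equality holding where $q>0$. The first equality shows that the $\R^2$-valued form
\begin{equation}\label{eq:omega}
\omega:=P\,dx-\nabla u\,du
\end{equation}
is closed, hence exact, in $\R^2$. It also shows that near a critical point $x_0$
\begin{equation}\label{eq:Pcrit}
P(x)=P(x_0)-\tfrac12\det D^2u(x_0)\,|x-x_0|^2+o(|x-x_0|^2).
\end{equation}

The first lemma is a form of Courant's theorem. We include the proof, which also gives the
known classification for $m(u)=0$.

\begin{lemma}\label{lem-2.1}
The function $u_e$ has at most $m(u)+1$ nodal domains. If $m(u)=0$, then $u$ is constant or is
a strictly monotone function of one variable.
\end{lemma}

\begin{proof}
Let $D_0,\dots,D_j$ be distinct nodal domains and let $v_i:=u_e\chi_{D_i}$. No nontrivial
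combination $w=\sum_{i=1}^jc_iv_i$ solves the linearized equation, since it vanishes on $D_0$.
Thus the functionals $Q_u(v_i,\cdot)$, $1\le i\le j$, are linearly independent on
$C^\infty_0(\R^2)$. Choose $\phi_1,\dots,\phi_j\in C_0^\infty(\R^2)$ with
$Q_u(v_i,\phi_l)=\delta_{il}$, and put $\phi=\sum c_i\phi_i$.

Let $\eta_R$ be logarithmic cut-off functions, equal to $1$ on $B_R$, with
$\int|\nabla\eta_R|^2\to0$. Testing the equation of $u_e$ with $\eta_R^2v_i$ gives
$Q_u(\eta_Rw,\eta_Rw)=\int w^2|\nabla\eta_R|^2$. Hence, as $R\to\infty$,
\[
Q_u(\eta_Rw-\e\phi,\eta_Rw-\e\phi)\le\big(o(1)-2\e+C\e^2\big)|c|^2 .
\]
Taking $\e$ small and then $R$ large, we obtain $m(u)\ge j$ by density.

If $m(u)=0$, no $u_e$ changes sign. By the strong maximum principle each $u_e$ vanishes
everywhere or nowhere. Choosing $e$ orthogonal to $\nabla u(0)$ gives the last assertion.
\end{proof}

We set
\[
a:=\liminf_{|x|\to\infty}u(x),\qquad b:=\limsup_{|x|\to\infty}u(x).
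\]
Every $s\in[a,b]$ is a limit value of $u$ at infinity.

\begin{lemma}\label{lem-2.2}
Assume $m(u)<\infty$. Every limit of translates $u(\cdot+x_j)$, with $|x_j|\to\infty$, has
index zero. Moreover $P$ has a limit $P_\infty$ at infinity, and $F\le P_\infty$ on $[a,b]$.
\end{lemma}

\begin{proof}
The form $Q_u$ is nonnegative on functions supported outside some ball, since otherwise there
would be infinitely many negative directions with disjoint supports. The translates are
precompact in $C^2_{loc}$, and so their limits have index zero.

By Lemma \ref{lem-2.1} such a limit is a bounded monotone solution of $V''+f(V)=0$. Its
$P$-function is constant and equals $F(\ell)$, where $\ell$ is a limit of $V$ and $f(\ell)=0$.
Therefore every limit value of $P$ at infinity is a critical value of $F$. These limit values
form an interval, because the exterior of a ball is connected. By Sard's theorem in one
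variable the interval is a point. The last assertion follows from $F(u)\le P$.
\end{proof}

Since the limits of translates are one-dimensional, for every $c>0$ we also have
\begin{equation}\label{eq:flat}
\nabla\vt(x)\to0\qquad\text{as }|x|\to\infty\text{ with }q(x)\ge c .
\end{equation}

\section{The critical point}\label{se:3}
From now until the end of Section \ref{se:6} we assume $m(u)=1$. By a \emph{line} we mean a
properly embedded $C^1$ copy of $\R$.

\begin{lemma}\label{lem-3.1}
For every $e$, the gradient of $u_e$ does not vanish on $Z_e$, and $Z_e$ is either a line or a
Jordan curve. All critical points of $u$ are nondegenerate, and $\nabla\vt\ne0$ at all other
points. The function $P$ is strictly monotone along each arc of $Z_e$ free of critical points.
\end{lemma}

\begin{proof}
If $u_e\equiv0$, translating test functions in the direction $e$ shows that $m(u)$ is $0$ or
$\infty$. If $u_e$ has a strict sign, testing its equation with $\phi^2/u_e$ gives $m(u)=0$.
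Hence $u_e$ changes sign. By Lemma \ref{lem-2.1} the sets $\{u_e>0\}$ and $\{u_e<0\}$ are
connected.

Suppose that $u_e$ and its gradient vanish at a point. By the Hartman--Wintner expansion there
are four short segments issuing from it on which, in cyclic order, $u_e$ has alternating
signs. Joining the two positive segments inside $\{u_e>0\}$ produces a Jordan curve which
separates the two negative ones. This is impossible. Thus $Z_e$ is a closed one-dimensional
submanifold. It is connected, because two of its components would already divide the plane
into three regions.

A critical point lies on every $Z_e$, so there $D^2u\,e\ne0$ for every $e$. At any other point
take $e=\nu^\perp$. Then $u_e=0$ and $\nabla u_e=q\nabla\vt$, so $\nabla\vt\ne0$. Finally,
$\vt$ is locally constant on $Z_e$ away from the critical points. By \eqref{eq:conj},
$\nabla P$ is there a nonzero tangent vector to $Z_e$.
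\end{proof}

We orient $Z_e$ by the vector $(\nabla u_e)^\perp$. Replacing $e$ by $-e$ reverses the
orientation. By the implicit function theorem, for $e'$ close to $e$ every compact arc of
$Z_e$ is $C^1$-close to an arc of $Z_{e'}$. The latter passes through the same interior
critical points, in the same order. Likewise, if $Z_e$ is a Jordan curve, then $Z_{e'}$ is a
nearby Jordan curve.

\begin{lemma}\label{lem-3.2}
The solution has one or two critical points, and at most one local extremum. If every $Z_e$ is
a line, it has exactly one critical point.
\end{lemma}

\begin{proof}
Suppose there is no critical point. Then $\nu:\R^2\to\mathcal S$ is an open map. Since $Z_e$
is connected and nonempty, $\nu$ takes exactly one of the two values $\pm e^\perp$. So its
image and the antipodal set are disjoint open sets covering $\mathcal S$, which is absurd.

Three critical points would have a cyclic order on the oriented curve $Z_e$. This order is
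locally constant in $e$ and is reversed when $e$ is replaced by $-e$, a contradiction. If
every $Z_e$ is a line, the same argument applies to the linear order of two critical points.

If there were two local extrema, an arc of $Z_e$ would join them. Along this arc $P$ is
strictly monotone, whereas by \eqref{eq:Pcrit} it has a strict local maximum at both
endpoints.
\end{proof}

Replacing $u$ by $-u$ and $f(s)$ by $-f(-s)$ does not affect Theorem \ref{teo:1}. We may
therefore assume that
\begin{equation}\label{eq:nomin}
u\text{ has no local minimum.}
\end{equation}

\begin{proposition}\label{prop-3.3}
Every $Z_e$ is a line.
\end{proposition}

\begin{proof}
Suppose that $Z_e$ is a Jordan curve. Changing the sign of $e$ and rotating, we may assume
that $e=e_1=(1,0)$ and that, for some $R>0$ and $\e\in(0,1)$,
\begin{equation}\label{eq:cone}
u_{e'}(x)<0\qquad\text{whenever }|x|\ge R\text{ and }|e'-e_1|\le\e .
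\end{equation}

\emph{Step 1: the limit on the right.} Let $\lambda:=\lim_{\tau\to+\infty}u(\tau,0)$. If
$x_1\ge R$, then \eqref{eq:cone} applies along the segment from $x$ to $(\tau,0)$ for large
$\tau$, and gives $u(x)>\lambda$. It also applies along the segment from $(\tau,0)$ to
$(\tau',y)$, when $\tau\ge R$ and $\tau'$ is large. Hence $u(\tau',y)\to\lambda$ as
$\tau'\to+\infty$, locally uniformly in $y$.

If $|x|$ is large, some ray from $x$ with a direction allowed in \eqref{eq:cone} misses $B_R$,
and so $u(x)>\lambda$. By \eqref{eq:nomin} it follows that $u>\lambda$ in $\R^2$.

\emph{Step 2: the running minimum.} Define
\[
v(x):=\min_{\tau\le x_1}u(\tau,x_2),\qquad w:=u-v .
\]
The function $v$ is Lipschitz and nonincreasing in $x_1$. By \eqref{eq:cone} and Step 1, $w$
has compact support. Locally, $v$ is a uniform limit of minima of finitely many translates of
$u$. By Kato's inequality it is therefore a supersolution, so that
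\[
\mu:=-\Delta v-f(v)=\Delta w+f(u)-f(v)
\]
is a nonnegative measure with compact support.

For $h>0$ put $d_hv(x):=\frac1{2h}\big(v(x+he_1)-v(x-he_1)\big)\le0$. The operator $d_h$ is
antisymmetric, so $\int\nabla d_hw\cdot\nabla w=0$. Consequently
\[
\begin{split}
\int|d_hv|\,d\mu&=\int\nabla d_hu\cdot\nabla w-\int\big(f(u)-f(v)\big)d_hv\\
&=-\int f(u)\,d_hw-\int\big(f(u)-f(v)\big)d_hv .
\end{split}
\]
Letting $h\to0$ we get
\begin{equation}\label{eq:noforce}
\lim_{h\to0}\int|d_hv|\,d\mu=-\int\de_1\big(F(u)-F(v)\big)=0 .
\end{equation}

\emph{Step 3: a corner of $v$.} By Sard's theorem there is a horizontal straight line
$\{x_2=y\}$ which meets $Z_e$, and does so transversally. For $x_2$ close to $y$, the function
$u(\cdot,x_2)$ then has finitely many critical points. They are nondegenerate and depend on
$x_2$ in a $C^1$ way, and the corresponding critical values are $C^2$ functions of $x_2$.

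The first critical point $p$ of $u(\cdot,y)$ is a local minimum. By Step 1 the number
\[
p':=\inf\{\tau>p:\ u(\tau,y)<u(p,y)\}
\]
is finite. It is neither a strict local minimum nor a strict local maximum of $u(\cdot,y)$,
hence $\de_1u(p',y)<0$. Near $(p',y)$ we have $v=\min\{u,g(x_2)\}$, where $g$ is the least of
the local minimum values to the left of $p'$, and $g(y)=u(p',y)$.

Being a minimum of finitely many $C^2$ functions, $g$ is $C^2$ on intervals arbitrarily close
to $y$. Over such an interval $\{u=g(x_2)\}$ contains a regular arc on which $\de_1u<0$. On
this arc $\mu$ has the positive density $|\nabla(u-g)|$ with respect to length, and
$|d_hv|\to\frac12|\de_1u|$. By Fatou's lemma this contradicts \eqref{eq:noforce}.
\end{proof}

By Lemma \ref{lem-3.2} there is exactly one critical point, and we place it at the origin. Put
$P_0:=P(0)$. In view of \eqref{eq:nomin} we are in one of two cases:
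\begin{itemize}
\item[(M)] the origin is a nondegenerate local maximum;
\item[(S)] the origin is a nondegenerate saddle.
\end{itemize}

\begin{proposition}\label{prop-3.4}
We have $P_0>P_\infty$ in case {\rm(M)} and $P_0<P_\infty$ in case {\rm(S)}. If $I$ is the
open interval with endpoints $P_0$ and $P_\infty$, then
\[
(P,\vt):\R^2\setminus\{0\}\to I\times\mathcal S
\]
is a $C^1$ diffeomorphism.
\end{proposition}

\begin{proof}
The origin divides the line $Z_e$ into two halves. Since $D^2u(0)$ is invertible, $\nu$ equals
$e^\perp$ on one of them and $-e^\perp$ on the other. Thus each fiber of $\vt$ is a single
half-line from the origin to infinity. Along it $P$ moves strictly monotonically from $P_0$ to
$P_\infty$, in the direction prescribed by \eqref{eq:Pcrit}. So the map is bijective. By
\eqref{eq:conj} its Jacobian is $-q^2|\nabla\vt|^2\ne0$.
\end{proof}

For $t\in I$ the set $\Gamma_t:=\{P=t\}$ is therefore a Jordan curve around the origin. It
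shrinks to the origin as $t\to P_0$, and leaves every compact set as $t\to P_\infty$. When
$\Gamma_t$ is traversed counterclockwise, $\vt$ increases by $2\pi$ in case (M) and decreases
by $2\pi$ in case (S), according to the index of the critical point.

\section{A symmetry criterion}\label{se:4}
Let $X(t,\vt)$ be the inverse of the diffeomorphism in Proposition \ref{prop-3.4}. We
introduce the $C^1$ functions
\[
U:=u(X),\qquad H:=X\cdot\nu,\qquad K:=X\cdot\nu^\perp .
\]
Writing
\[
q(s,t):=\sqrt{2(t-F(s))^+},
\]
we have $|\nabla u|(X)=q(U,t)$, which we still abbreviate by $q$.

The identity $d\omega=0$ reads $dP\wedge dx=d(q\nu)\wedge du$. Since $q\,dq=dP-f(u)\,du$, it
gives
\[
X_\vt=\frac{U_\vt}q\,\nu-qU_t\,\nu^\perp .
\]
Moreover $U_t=q\,\nu\cdot X_t$. Hence
\begin{equation}\label{eq:system}
H_t=\frac{U_t}q,\qquad H_\vt=K+\frac{U_\vt}q,\qquad K_\vt=-H-qU_t .
\end{equation}

The function that decides the symmetry of $u$ is
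\begin{equation}\label{eq:S}
S_t(\vt):=\int_a^{U(t,\vt)}q(s,t)\,ds .
\end{equation}
It is bounded uniformly in $t$ and $\vt$. On $\Gamma_t$ we have $\omega=t\,dx-\nu\,dS_t$.
Integrating over $\Gamma_t$, and then by parts, we obtain
\begin{equation}\label{eq:balance}
\int_{\mathcal S}S_t\,\nu\,d\vt=0 .
\end{equation}

\begin{proposition}\label{prop-4.1}
Assume that $S_t\to S_\infty$ in $L^2(\mathcal S)$ as $t\to P_\infty$, and that
$S_\infty(\psi+\vt)=S_\infty(\psi-\vt)$ for some $\psi$ and almost every $\vt$. Then $u$ is
symmetric with respect to the straight line through the origin of direction
$(\cos\psi,\sin\psi)$.
\end{proposition}

\begin{proof}
After a rotation we have $\psi=0$. The functions
\[
\tilde U(t,\vt):=U(t,-\vt),\qquad\tilde H(t,\vt):=H(t,-\vt),\qquad\tilde K(t,\vt):=-K(t,-\vt)
\]
also solve \eqref{eq:system}, with $\tilde q=q(\tilde U,t)$ in place of $q$. Every number $s$
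between $U$ and $\tilde U$ is a value of $u$ on the connected curve $\Gamma_t$, and so
$q(s,t)>0$. We can thus define the $C^1$ functions
\[
\Sigma:=\int_{\tilde U}^Uq(s,t)\,ds,\qquad
\tau:=\int_{\tilde U}^U\frac{ds}{q(s,t)},\qquad
\rho:=\int_{\tilde U}^U\frac{ds}{q(s,t)^3},
\]
and $A:=H-\tilde H-\tau$. They are all odd in $\vt$, and $\rho\Sigma\ge0$. Since
$\de_tq(s,t)=1/q(s,t)$,
\[
\tau_\vt=\frac{U_\vt}q-\frac{\tilde U_\vt}{\tilde q},\qquad
\tau_t=\frac{U_t}q-\frac{\tilde U_t}{\tilde q}-\rho,\qquad
\Sigma_t=qU_t-\tilde q\tilde U_t+\tau .
\]
Together with \eqref{eq:system} this yields
\begin{equation}\label{eq:key}
A_\vt=K-\tilde K,\qquad A_t=\rho,\qquad A_{\vt\vt}+A=-\Sigma_t .
\end{equation}

Expand $\Sigma=\sum_{j\ge1}\sigma_j(t)\sin j\vt$ and $A=\sum_{j\ge1}a_j(t)\sin j\vt$. By
\eqref{eq:key} we have $\sigma_j'=(j^2-1)a_j$. Since $\Sigma\to0$ uniformly as $t\to P_0$, it
follows that $\sigma_1\equiv0$. Consider
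\[
N(t):=\frac\pi2\sum_{j\ge2}\frac{\sigma_j(t)^2}{j^2-1}\ge0 .
\]
Then $N'=\int_{\mathcal S}A\Sigma\,d\vt$, and by \eqref{eq:key}
\[
N''=\int_{\mathcal S}\rho\Sigma\,d\vt+\int_{\mathcal S}\big(A_\vt^2-A^2\big)\,d\vt\ge0 .
\]
Here we used Wirtinger's inequality, which applies because $A$ is odd.

The nonnegative convex function $N$ tends to zero as $t\to P_0$. It also tends to zero as
$t\to P_\infty$, because $\Sigma(t,\vt)=S_t(\vt)-S_t(-\vt)$. Hence $N\equiv0$. This gives
$\Sigma\equiv0$, that is $U\equiv\tilde U$, and then $\tau\equiv\rho\equiv0$.

By \eqref{eq:key}, $A=H-\tilde H$ is independent of $t$. It tends to zero as $t\to P_0$, so
$H\equiv\tilde H$ and $K\equiv\tilde K$. Therefore $X(t,-\vt)$ is the reflection of $X(t,\vt)$
in the $x_1$-axis, and $u$ takes the same value at these two points.
\end{proof}

\section{The ends of the level sets}\label{se:5}
We now show that $S_t$ has a limit and describe it. The starting point is an integrability
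property of $P-P_\infty$, whose proof differs in the two cases.

\begin{lemma}\label{lem-5.1}
We have
\[
\int_{\{a<u<b\}}|P-P_\infty|\,q^2\,dx<\infty .
\]
\end{lemma}

\begin{proof}
\emph{Case} (S). Here $P<P_\infty$. For $t\in I\cup\{P_\infty\}$ let $\xi^t:\R^2\to\R^2$ be
the primitive of $t\,dx-\omega$ which vanishes at the origin. Then
\[
D\xi^t=(t-P)\,\mathrm{Id}+\nabla u\otimes\nabla u .
\]
For $t\in I$ this matrix is positive definite inside $\Gamma_t$. So $\xi^t$ maps the interior
of $\Gamma_t$ into the convex hull of $\xi^t(\Gamma_t)$. Along $\Gamma_t$ we have
$d\xi^t=\nu\,dS_t$, and an integration by parts shows that the diameter of $\xi^t(\Gamma_t)$
is at most $(2+2\pi)\sup|S_t|$. Hence $|\xi^t|\le C$ inside $\Gamma_t$, with $C$ independent
of $t$.

Letting $t\to P_\infty$ at a fixed point, we get $|\xi^{P_\infty}|\le C$ in $\R^2$. This map
is injective, since its differential is positive definite everywhere. Its Jacobian
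$(P_\infty-P)(P_\infty-P+q^2)$ is therefore integrable.

\emph{Case} (M). Here $P>P_\infty$, and $u\ge a$ by \eqref{eq:nomin}. Since
$F(u(0))=P_0>P_\infty$, Lemma \ref{lem-2.2} gives $u(0)>b$. Let $\zeta$ be a smooth convex
function on $[P_\infty,P_0]$ which vanishes near $P_\infty$ and satisfies $0\le\zeta'\le1$.

Put $\kappa:=\operatorname{div}\nu=\nu^\perp\cdot\nabla\vt$. By \eqref{eq:conj} we have
$\nu\cdot\nabla P=-q^2\kappa$, and also $du\wedge d\vt=q\kappa\,dx_1\wedge dx_2$. The
Lipschitz field $(b-u)^+\zeta(P)\nu$ has compact support in $\R^2\setminus\{0\}$. Integrating
its divergence gives
\[
\int_{\{u<b\}}\zeta(P)\,q\,dx=-\int(b-u)^+\Big(\zeta'(P)q-\frac{\zeta(P)}q\Big)\,du\wedge d\vt .
\]
For $s\ge a$ and $t\in I$ define
\[
G(s,t):=\int_b^s(b-r)^+\Big(\zeta'(t)\,q(r,t)-\frac{\zeta(t)}{q(r,t)}\Big)dr ,
\]
with $G=0$ for $s\ge b$. This is a $C^1$ function, because $F\le P_\infty<t$ on $[a,b]$. The
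composite $G(u,P)$ has compact support in $\R^2\setminus\{0\}$, so
$\int d\big(G(u,P)\big)\wedge d\vt=0$. It follows that
\begin{equation}\label{eq:Gt}
\int_{\{u<b\}}\zeta(P)\,q\,dx=\int(\de_tG)(u,P)\,dP\wedge d\vt .
\end{equation}

For $r\in[a,b]$ we have $0\le\zeta(t)\le t-P_\infty\le\frac12q(r,t)^2$. Hence
\[
|\de_tG(s,t)|=\Big|\int_b^s(b-r)^+\Big(\zeta''q+\frac\zeta{q^3}\Big)dr\Big|
\le(b-a)\int_a^b\Big(\zeta''(t)\,q(r,t)+\frac1{2q(r,t)}\Big)dr .
\]
The right hand side has bounded integral over $t\in I$, uniformly in $\zeta$, since
$\int_I\zeta''\le1$ and $\int_Iq(r,t)^{-1}dt\le q(r,P_0)$. By Proposition \ref{prop-3.4}, the
integral \eqref{eq:Gt} is thus bounded independently of $\zeta$. We let $\zeta(t)$ tend to
$t-P_\infty$ and recall that $q$ is bounded.
\end{proof}

Consider the open, possibly empty, set
\[
\mathcal W:=\{s\in(a,b):\ F(s)<P_\infty\}.
\]
If $s\ne u(0)$, the components of $\{u=s\}$ are lines or Jordan curves. A Jordan curve must
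surround an extremum, and two nested ones would have a further extremum between them. So there
is at most one compact component. Each line has two \emph{ends}.

\begin{proposition}\label{prop-5.2}
Let $s\in\mathcal W$, $s\ne u(0)$. Then $\{u=s\}$ has at most four ends, and $\nu$ has a limit
along each of them. In case {\rm(M)} the set $T_s$ of these limits has at most two elements.

Moreover, if $J\subset\mathcal W$ is a compact interval containing $s$, then
\begin{equation}\label{eq:band}
\operatorname{dist}(\nu(x),T_s)\to0\qquad\text{as }|x|\to\infty\text{ with }u(x)\in J .
\end{equation}
When $T_s$ is empty this means that $\{u\in J\}$ is bounded.
\end{proposition}

\begin{proof}
\emph{Step 1: convergence of the normal.} Let $[s_1,s_2]\subset\mathcal W$ contain $J$ in its
interior. By Lemma \ref{lem-2.2}, outside a large ball $B_R$ we have $q\ge c>0$ on the set
$\{s_1\le u\le s_2\}$. By Lemma \ref{lem-5.1} and the coarea formula we can choose $s_1$ and
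$s_2$ so that
\begin{equation}\label{eq:L1}
\int_{\{u=s_i\}\setminus B_R}|P-P_\infty|\,d\mathcal H^1<\infty,\qquad i=1,2 .
\end{equation}

For $x$ far away with $s_1\le u(x)\le s_2$, let $\Lambda_x$ be the gradient trajectory through
$x$ from the level $s_1$ to the level $s_2$. Its length is at most $(s_2-s_1)/c$. By
\eqref{eq:flat}, $\nu=\nu(x)+o(1)$ on $\Lambda_x$ as $|x|\to\infty$. Therefore
\[
\int_{\Lambda_x}(\omega-P_\infty dx)=\int_{s_1}^{s_2}\Big(\frac{P-P_\infty}q-q\Big)\nu\,du
=-\nu(x)\int_{s_1}^{s_2}q(r,P_\infty)\,dr+o(1),
\]
and the last integral is positive.

Let $x$ and $x'$ lie far out on the same end of $\{u=s\}$. The gradient flow carries the arc
between them onto an arc of $\{u=s_1\}$ and onto an arc of $\{u=s_2\}$. These two arcs form a
closed curve together with $\Lambda_x$ and $\Lambda_{x'}$. On them
$\omega-P_\infty dx=(P-P_\infty)\,dx$, whose integral tends to zero by \eqref{eq:L1}. Since
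$\omega$ is exact, $\nu(x)-\nu(x')\to0$. So $\nu$ converges along the end. The outgoing unit
tangent then converges as well, and $x/|x|$ has the same limit. We call it the direction of
the end.

\emph{Step 2: the ends alternate.} Call an end positive if $\nabla u$ points to the left when
one moves out along it, and negative otherwise. Take a disc $B$ containing the region bounded
by the compact component of $\{u=s\}$, if there is one. Only finitely many lines of $\{u=s\}$
meet $B$. Let $j$ be their number, and suppose $j\ge1$.

Color the regions into which these lines divide the plane with two colors, changing color
across each line. In $B$, outside the compact component, the sign of $u-s$ changes exactly
across the same lines. Hence $\nabla u$ points into the same color along all of them. Since
the colors alternate at infinity, the $2j$ ends are alternately positive and negative in their
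counterclockwise order.

\emph{Step 3: counting.} The last points at which these ends meet a large circle occur in the
cyclic order of the ends. So do the last points at which they meet $\Gamma_t$, for $t$ close
to $P_\infty$. Consider the increments, between consecutive points, of the polar angle along
the circle and of $\vt$ along $\Gamma_t$. Passing to the limit along subsequences, we obtain
numbers $\alpha_i$ and $\beta_i$, $1\le i\le2j$, with
\[
\alpha_i\ge0,\qquad\sum\alpha_i=2\pi,\qquad\sum|\beta_i|=2\pi ,
\]
and with $\beta_i\ge0$ in case (M). Modulo $2\pi$, $\alpha_i$ is the angle between the
directions of two consecutive ends, and $\beta_i$ is the angle between their limit normals. By
Step 2, $\beta_i-\alpha_i$ is an odd multiple of $\pi$. Thus
\[
2j\pi\le\sum|\beta_i-\alpha_i|\le\sum\big(|\beta_i|+\alpha_i\big)=4\pi ,
\]
and $j\le2$. As $B$ can be arbitrarily large, there are at most four ends.

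If $j=2$ in case (M), equality gives $|\beta_i-\alpha_i|=\beta_i+\alpha_i=\pi$ for each $i$.
Then $\beta_i\in\{0,\pi\}$, and there are only two distinct limit normals.

Finally, if $|x|$ is large and $u(x)\in J$, then $\Lambda_x$ meets one of the ends of
$\{u=s\}$. Hence \eqref{eq:band} follows from Step 1.
\end{proof}

\begin{proposition}\label{prop-5.3}
For $s\in\mathcal W$ there are sets $\Theta_s\subset\mathcal S$, defined up to finitely many
points, with the following properties.
\begin{enumerate}[\rm(a)]
\item The set $\Theta_s$ is nonincreasing and locally constant in $s$.
\item In case {\rm(M)} it is an arc, and in case {\rm(S)} it is a union of at most two arcs.
The empty set and the whole circle are allowed. For $s\ne u(0)$ the endpoints of the arcs
belong to $T_s$.
\item As $t\to P_\infty$, the functions $S_t$ converge in $L^2(\mathcal S)$ to
\[
S_\infty=\int_{\mathcal W}q(s,P_\infty)\,\chi_{\Theta_s}\,ds ,
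\qquad\text{and}\qquad\int_{\mathcal S}S_\infty\,\nu\,d\vt=0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J\subset\mathcal W$ be a compact interval with nonempty interior, and take $s\in J$ with
$s\ne u(0)$. Let $E$ be a compact arc of $\mathcal S\setminus T_s$. By \eqref{eq:band},
$U(t,\vt)\notin J$ for $\vt\in E$ and all $t$ close to $P_\infty$. By connectedness, $U$ then
stays above $J$ or stays below $J$ for all these $(t,\vt)$. So for every $r\in J$
\[
\chi_{\{U(t,\cdot)>r\}}\to\chi_{\Theta_r}\qquad\text{pointwise on }\mathcal S\setminus T_s ,
\]
where $\Theta_r$ is a union of components of $\mathcal S\setminus T_s$ which does not depend
on $r\in J$. Properties (a) and (b) follow from this and Proposition \ref{prop-5.2}.

The distance of $U(t,\cdot)$ from $[a,b]$ tends to zero uniformly, and
$q(\cdot,t)\to q(\cdot,P_\infty)$ locally uniformly. Therefore
\[
S_t=\int_{\mathcal W}q(r,P_\infty)\,\chi_{\{U(t,\cdot)>r\}}\,dr+o(1)
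\]
uniformly on $\mathcal S$. Dominated convergence and \eqref{eq:balance} give (c).
\end{proof}

\section{The case of a maximum and the case of a saddle}\label{se:6}
We can now complete the proof of Theorem \ref{teo:1}. If $S_\infty$ is constant, Proposition
\ref{prop-4.1} applies to every direction and $u$ is radial. We show that this is what happens
in case (M).

\begin{proposition}\label{prop-6.1}
In case {\rm(M)}, alternative {\rm(i)} of Theorem \ref{teo:1} holds.
\end{proposition}

\begin{proof}
We neglect null sets. The arcs $\Theta_s$ are nested. The union of those of length at most
$\pi$ is an arc of length at most $\pi$. It is contained in the intersection of the others,
which is an arc of length at least $\pi$. Hence there is a half-circle such that each
$\Theta_s$ either contains it or is contained in it.

If $e$ is the midpoint of this half-circle, then
\[
\int_{\Theta_s}\nu\cdot e\,d\vt\ge0 ,
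\]
with equality only when $\Theta_s$ is empty or is the whole circle. By Proposition
\ref{prop-5.3}(c) equality holds for almost every $s\in\mathcal W$. So $S_\infty$ is constant
and $u$ is radial.

It is strictly monotone in $|x|$ because the origin is its only critical point. By Lemma
\ref{lem-2.2} its limit $\ell$ is a constant solution of index zero, which means $f(\ell)=0$
and $f'(\ell)\le0$. Finally $F(\ell)=P_\infty<P_0=F(u(0))$.
\end{proof}

\begin{proposition}\label{prop-6.2}
In case {\rm(S)}, alternative {\rm(ii)} of Theorem \ref{teo:1} holds.
\end{proposition}

\begin{proof}
The solution has no local extremum, so its range is $(a,b)$. Since $F(u)\le P<P_\infty$, we
have $\mathcal W=(a,b)$. Along a sequence on which $u\to b$, a limit of translates attains its
maximum. By Lemmas \ref{lem-2.1} and \ref{lem-2.2} it is the constant $b$. Thus $f(b)=0$ and
$F(b)=P_\infty$. The same holds for $a$, and \eqref{eq:wells} is proved.

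By Proposition \ref{prop-5.3} the set $\Theta=\Theta_s$ does not depend on $s$, the function
$S_\infty$ is a positive multiple of $\chi_\Theta$, and
\begin{equation}\label{eq:final}
\int_\Theta\nu\,d\vt=0 .
\end{equation}
The set $\Theta$ is neither empty nor the whole circle, since a radial function cannot have a
saddle at its center. By \eqref{eq:final} it is not a single arc. So it consists of two arcs,
with midpoints $e',e''$ and positive lengths $l',l''$ such that $l'+l''<2\pi$. Now
\eqref{eq:final} reads
\[
\sin\frac{l'}2\;e'+\sin\frac{l''}2\;e''=0 .
\]
It follows that $e''=-e'$ and $l'=l''\in(0,\pi)$. Hence $\Theta$ is symmetric with respect to
two orthogonal axes, and by Proposition \ref{prop-4.1} so is $u$. We take them as coordinate
axes, labelled so that $\de_{11}u(0)>0>\de_{22}u(0)$.

The $x_2$-axis is contained in the line $Z_{e_1}$, so it coincides with it. Thus $\de_1u>0$
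for $x_1>0$. In the same way $\de_2u<0$ for $x_2>0$. In the first quadrant we obtain
$\de_\theta u=x_1\de_2u-x_2\de_1u<0$.

For $s\in(a,b)\setminus\{u(0)\}$, the set $T_s$ has at most four elements and contains the
four endpoints of $\Theta$, so it consists of them. These vectors are not parallel to the axes
and do not depend on $s$. By symmetry, $\{u=s\}$ has an end in the first quadrant, with a
direction $(\cos\gamma,\sin\gamma)$ where $\gamma\in(0,\frac\pi2)$ is independent of $s$. By
angular monotonicity, for large $r$ we have $u(r\cos\theta,r\sin\theta)>s$ if
$0\le\theta<\gamma$, and $u(r\cos\theta,r\sin\theta)<s$ if $\gamma<\theta\le\frac\pi2$. Since
$s$ can be taken arbitrarily close to $a$ or to $b$, the stated limits follow.
\end{proof}

Propositions \ref{prop-6.1} and \ref{prop-6.2} prove Theorem \ref{teo:1}. In alternative (ii),
Lemma \ref{lem-2.2} also describes $u$ along each of the four ends: its translates converge to
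the one-dimensional heteroclinic solution joining $a$ and $b$.

\section{Applications}\label{se:7}
Consider first the scalar field equation
\[
-\Delta u+u=|u|^{p-1}u\qquad\text{in }\R^2,\qquad p>1 .
\]
No pair satisfies \eqref{eq:wells}, and $0$ is the only zero of $f$ at which $f'\le0$. By
Theorem \ref{teo:1}, a bounded solution of index one is radial, has a sign and tends to zero.
By Kwong's uniqueness theorem \cite{K} it is the ground state, up to sign and translations.
Corollary \ref{cor:1} gives radial symmetry in the same way for every unbalanced bistable
nonlinearity, and for nonlinearities which oscillate arbitrarily near the limit of the
solution.

Next take $F(s)=-(1-s^2)^{2j}$, with $j$ a positive integer. The zeros of $f$ with $f'\le0$
are $\pm1$, and they are global maxima of $F$. So alternative (i) is impossible, and every
bounded solution of index one is a doubly symmetric saddle with four ends. For $j=1$ this is
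the Allen--Cahn equation. We then recover the classification that follows from \cite{WW} and
\cite{Gui2}, and solutions of index one exist by \cite{GLW}. For $j\ge2$ the wells are
degenerate and the heteroclinic solution decays only algebraically, but the conclusion is the
same.

Finally, let $u_\e$ be uniformly bounded solutions of $-\e^2\Delta u=f(u)$ in a planar domain
$\Omega$, with Morse index at most one. If
$\operatorname{dist}(x_\e,\de\Omega)/\e\to\infty$, a subsequence of $u_\e(x_\e+\e\,\cdot)$
converges in $C^2_{loc}$ to a bounded solution of \eqref{P} of index at most one. Lemma
\ref{lem-2.1} and Theorem \ref{teo:1} therefore list the possible interior profiles for every
$f\in C^1(\R)$: a constant, a monotone layer, a radial spike, or a symmetric crossing of two
layers.

\begin{thebibliography}{9999}

\bibitem[BCN]{BCN}{\sc H. Berestycki, L. Caffarelli, L. Nirenberg}, Further qualitative
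properties for elliptic equations in unbounded domains, Ann. Scuola Norm. Sup. Pisa Cl. Sci.
{\bf 25} (1997) 69-94

\bibitem[B]{B}{\sc F. Brock}, Continuous rearrangement and symmetry of solutions of elliptic
problems, Proc. Indian Acad. Sci. Math. Sci. {\bf 110} (2000) 157-204

\bibitem[CC]{CC}{\sc X. Cabr\'e, S. Chanillo}, Stable solutions of semilinear elliptic
problems in convex domains, Selecta Math. {\bf 4} (1998) 1-10

\bibitem[D]{D}{\sc E.N. Dancer}, Stable and finite Morse index solutions on $\R^n$ or on
bounded domains with small diffusion, Trans. Amer. Math. Soc. {\bf 357} (2005) 1225-1243

\bibitem[F]{F}{\sc A. Farina}, One-dimensional symmetry for solutions of quasilinear equations
in $\R^2$, Boll. Unione Mat. Ital. Sez. B {\bf 6} (2003) 685-692

\bibitem[GG]{GG}{\sc N. Ghoussoub, C. Gui}, On a conjecture of De Giorgi and some related
problems, Math. Ann. {\bf 311} (1998) 481-491

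\bibitem[GNN]{GNN}{\sc B. Gidas, W.M. Ni, L. Nirenberg}, Symmetry of positive solutions of
nonlinear elliptic equations in $\R^n$, Adv. in Math. Suppl. Stud. {\bf 7a} (1981) 369-402

\bibitem[G]{G}{\sc F. Gladiali}, A monotonicity result under symmetry and Morse index
constraints in the plane, arXiv:1904.03905

\bibitem[GPW]{GPW}{\sc F. Gladiali, F. Pacella, T. Weth}, Symmetry and nonexistence of low
Morse index solutions in unbounded domains, J. Math. Pures Appl. {\bf 93} (2010) 536-558

\bibitem[Gu1]{Gui1}{\sc C. Gui}, Hamiltonian identities for elliptic partial differential
equations, J. Funct. Anal. {\bf 254} (2008) 904-933

\bibitem[Gu2]{Gui2}{\sc C. Gui}, Symmetry of some entire solutions to the Allen--Cahn equation
in two dimensions, J. Differential Equations {\bf 252} (2012) 5853-5874

\bibitem[GLW]{GLW}{\sc C. Gui, Y. Liu, J. Wei}, On variational characterization of four-end
solutions of the Allen--Cahn equation in the plane, J. Funct. Anal. {\bf 271} (2016) 2673-2700

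\bibitem[HN]{HN}{\sc F. Hamel, N. Nadirashvili}, A Liouville theorem for the Euler equations
in the plane, Arch. Ration. Mech. Anal. {\bf 233} (2019) 599-642

\bibitem[HW]{HW}{\sc P. Hartman, A. Wintner}, On the local behavior of solutions of
non-parabolic partial differential equations, Amer. J. Math. {\bf 75} (1953) 449-476

\bibitem[KLP]{KLP}{\sc M. Kowalczyk, Y. Liu, F. Pacard}, The space of 4-ended solutions to the
Allen--Cahn equation in the plane, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 29}
(2012) 761-781

\bibitem[K]{K}{\sc M.K. Kwong}, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in
$\R^n$, Arch. Ration. Mech. Anal. {\bf 105} (1989) 243-266

\bibitem[LY]{LY}{\sc Q. Li, H. Yang}, Rigidity of stationary domains for Robin torsion in the
plane, arXiv:2611.21050

\bibitem[LW]{LW}{\sc Y. Liu, J. Wei}, Classification of finite Morse index solutions to the
elliptic sine-Gordon equation in the plane, Rev. Mat. Iberoam. {\bf 38} (2022) 355-432

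\bibitem[LR]{LR}{\sc F.J. L\'opez, A. Ros}, Complete minimal surfaces with index one and
stable constant mean curvature surfaces, Comment. Math. Helv. {\bf 64} (1989) 34-43

\bibitem[M]{M}{\sc C. Mantoulidis}, Allen--Cahn min-max on surfaces, J. Differential Geom.
{\bf 117} (2021) 93-135

\bibitem[Mo]{Mo}{\sc L. Modica}, A gradient bound and a Liouville theorem for nonlinear
Poisson equations, Comm. Pure Appl. Math. {\bf 38} (1985) 679-684

\bibitem[P]{Pa}{\sc F. Pacella}, Symmetry results for solutions of semilinear elliptic
equations with convex nonlinearities, J. Funct. Anal. {\bf 192} (2002) 271-282

\bibitem[PW]{PW}{\sc F. Pacella, T. Weth}, Symmetry of solutions to semilinear elliptic
equations via Morse index, Proc. Amer. Math. Soc. {\bf 135} (2007) 1753-1762

\bibitem[S]{S}{\sc P. Smyrnelis}, Gradient estimates for semilinear elliptic systems and other
related results, Proc. Roy. Soc. Edinburgh Sect. A {\bf 145} (2015) 1313-1330

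\bibitem[WW]{WW}{\sc K. Wang, J. Wei}, Finite Morse index implies finite ends, Comm. Pure
Appl. Math. {\bf 72} (2019) 1044-1119

\end{thebibliography}
\end{document}
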